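\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{P}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[The quantum sl(N) graph invariant and vanishing cycles]{The quantum sl(N) graph invariant and vanishing cycles on a moduli space}
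\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lobb and Zentner attached a moduli space of $SU(N)$ representations to a colored trivalent planar graph, and found that its Poincar\'e polynomial need not be the quantum $\mathfrak{sl}(N)$ polynomial. We show that this space is the critical locus of a holomorphic function, and that its cohomology with coefficients in the vanishing cycles is the $\mathfrak{sl}(N)$ state space of the graph. This holds over the integers and equivariantly. We determine exactly when ordinary equivariant cohomology gives the state space. We also obtain the rational Khovanov--Rozansky homology of every link as the cohomology of a perverse sheaf on a moduli space of decorations of a diagram.
\end{abstract}

\maketitle

\section*{Introduction}
Murakami, Ohtsuki, and Yamada \cite{MOY} compute the quantum $\mathfrak{sl}(N)$ polynomial of a link from polynomials $P_N(\Gamma)$ of colored trivalent planar graphs. Khovanov and Rozansky \cite{KR} replace $P_N(\Gamma)$ by a graded group, the state space of $\Gamma$, and assemble these groups into $\mathfrak{sl}(N)$ link homology.

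Guided by instanton Floer homology, Lobb and Zentner \cite{LZ} attached to $\Gamma$ a moduli space $\M(\Gamma)$ of $SU(N)$ representations of its complement. Their motivating hypothesis was that the Poincar\'e polynomial of $\M(\Gamma)$ is $P_N(\Gamma)$, up to a power of $q$. They found a counterexample, and proved that the Euler characteristic of $\M(\Gamma)$ is $P_N(\Gamma)(1)$.

We show that the hypothesis becomes true for every graph once the coefficients are changed. Although $\M(\Gamma)$ is defined by real equations, it is the critical locus of a holomorphic function. It therefore carries a perverse sheaf of vanishing cycles. The cohomology of this sheaf is the state space itself, with its grading and its module structure. The construction also tells us when constant coefficients suffice, and it extends from graphs to links.

Section 1 states the three theorems and describes earlier work. They are proved in Section 2.

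\section{Background and Results}

\subsection{Webs, state spaces, and the moduli space}
Fix $N\geq 2$. A \emph{web} is an oriented trivalent graph in the plane, possibly with circle components, with edges colored from $\{1,\dots,N\}$. At each vertex, either edges of colors $a$ and $b$ merge into an edge of color $a+b$, or the reverse happens.

Throughout, $G$ is either $GL_N(\C)$ or the trivial group, and $\Bbbk=H_G^*(\mathrm{pt};\Z)$. Thus $\Bbbk$ is $\Z[e_1,\dots,e_N]$ or $\Z$. We write $\F_G(\Gamma)$ for the state space of a web over $\Bbbk$, in the form given by Robert and Wagner \cite{RW}, and we omit $G$ when it is trivial. It is a free graded $\Bbbk$-module of graded rank $P_N(\Gamma)$ \cite[Corollary 3.31]{RW}. Foams, the cobordisms between webs, induce maps of state spaces. In particular, each edge of color $a$ gives operators $e_1,\dots,e_a$ of degrees $2,\dots,2a$, which we call \emph{dots}.

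\begin{definition}[\cite{LZ,Gr}]
A decoration of $\Gamma$ assigns an $a$-dimensional subspace of $\C^N$ to each edge of color $a$, so that at every vertex the largest of the three subspaces is the orthogonal direct sum of the other two. The space of decorations is $\M(\Gamma)$.
\end{definition}

This is the space of $SU(N)$ representations of the complement of $\Gamma$ with prescribed conjugacy classes on meridians \cite[Section 1.3]{LZ}, \cite{Gr}. It has an action of $U(N)$, and a tautological vector bundle for each edge. Hypothesis 1.4 of \cite{LZ} is the assertion that
\begin{equation}\label{hyp}
q^C\sum_i q^i\dim H_i(\M(\Gamma))=P_N(\Gamma)\quad\text{for some } C\in\Z .
\end{equation}

\subsection{A potential and the main theorem}\label{construction}
An \emph{upward web} is a web in the strip $\R\times[0,1]$ whose edges all point upward, with $k$ endpoints of color $N$ on each boundary line. Its state space is that of its closure. As a technical device we allow upward webs to have colors greater than $N$. Such a web has no decorations, and its state space is zero.

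Any web $\Gamma$ can be turned into an upward web. Isotope it into the strip so that the edges point upward near each vertex and the height function on the edges is Morse. Let $\alpha_1,\dots,\alpha_k$ be the maximal arcs on which $\Gamma$ points downward. Extend them to disjoint monotone curves from the bottom of the strip to the top, crossing the rest of $\Gamma$ transversally and away from the vertices. Orient these curves upward. Give $\alpha_i$ the color $N-a$ if it had color $a$, and give the extensions the color $N$. The two ends of $\alpha_i$ are now trivalent vertices.

Finally, replace each crossing of an $N$-colored strand with an $a$-colored strand by the \emph{crossing web}. In this web the incoming $N$-edge splits into the outgoing $a$-edge and an $(N-a)$-edge, and the latter merges with the incoming $a$-edge. Erase edges of color $0$. We call the result an \emph{upward presentation} of $\Gamma$. It has the same moduli space and state space as $\Gamma$ (Lemma \ref{upward}).

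Now let $\Gamma$ be an upward web and put $d=Nk$. Write $\C^d$ as a sum of $k$ copies of $\C^N$, and let $E_j$ be the sum of the first $j$ copies. Let $\Fl$ be the variety of flags with the same dimensions as $E=(E_j)$. For a region $R$ of the strip, let $n(R)$ be the sum of the colors met by a horizontal path from the far left to $R$.

Let $B(\Gamma)$ be the variety of ways to choose a subspace $V_R\subset\C^d$ of dimension $n(R)$ for every region, subject to two conditions:
\begin{itemize}
\item $V_R\subset V_{R'}$ whenever an edge has $R$ on its left and $R'$ on its right;
\item the regions along the bottom of the strip carry the flag $E$.
\end{itemize}
Reading from the bottom, each splitting vertex opens one new region and contributes a Grassmannian of choices. So $B(\Gamma)$ is a tower of Grassmann bundles. The regions along the top define a projective map $\pi:B(\Gamma)\to\Fl$.

Let $U$ be the group of block lower unitriangular matrices, with blocks of size $N$. We identify it with an open subset of $\Fl$ by $u\mapsto uE$. Put
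\[
\chi(u)=\sum_{j=1}^{k-1}\tr u_{j+1,j},\qquad X=\pi^{-1}(U),\qquad W=\chi\circ\pi:X\to\C .
\]
Then $X$ is a smooth variety with an action of $GL_N(\C)$, and $W$ is invariant. For a constructible complex $K$ on $X$, its vanishing cycles are
\[
\varphi_WK=\big(R\Gamma_{\{\re W\leq0\}}K\big)\big|_{W^{-1}(0)} .
\]
This functor preserves perverse sheaves \cite[Chapters 8 and 10]{KS}. The perverse sheaf
\[
\cP_\Gamma=\varphi_W\Z_X[\dim X]
\]
is supported on the critical locus $\Crit W$.

\begin{theorem}\label{main}
Let $\Gamma$ be a web, and construct $(X,W)$ from any upward presentation.
\begin{enumerate}
\item $\Crit W$ is a connected projective variety, and it is $U(N)$-equivariantly homeomorphic to $\M(\Gamma)$.
\item There is an isomorphism of graded $\Bbbk$-modules
\[
H^*_G(\M(\Gamma);\cP_\Gamma)\cong\F_G(\Gamma)
\]
taking the Chern classes of the tautological bundles to the dots. In particular $H^*(\M(\Gamma);\cP_\Gamma)$ is torsion-free, and
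\[
\sum_i q^i\operatorname{rank}H^i(\M(\Gamma);\cP_\Gamma)=P_N(\Gamma).
\]
\item For upward webs the isomorphism is natural in foams. Up to sign, the elementary foams act by pull-back and push-forward along maps between the varieties $B(\Gamma)$.
\end{enumerate}
\end{theorem}

For example, take $N=2$ and the upward web with successive colors
\[
(2,2),\quad(1,1,1,1),\quad(1,2,1),\quad(1,1,1,1),\quad(2,2).
\]
It presents a single circle. Here $X$ consists of two lines $l,l'\subset\C^2$ and a $2\times2$ matrix $A$ with $Al=0$ and $\operatorname{im}A\subset l'$, and $W=\tr A$. The critical locus is $\{A=0,\ l=l'\}=\CP^1$, and $\cP_\Gamma=\Z_{\CP^1}[1]$. Its Poincar\'e polynomial is $q^{-1}+q$.

\subsection{When ordinary cohomology suffices}
A \emph{state} of $\Gamma$ is a decoration by coordinate subspaces. We regard it as a choice of a subset of $\{1,\dots,N\}$ for each edge. For $i\neq j$, the edges whose subset contains exactly one of $i,j$ form disjoint circles, the \emph{$(i,j)$-cycles}. Let $\kappa(\sigma)$ be the number of cycles of the state $\sigma$, summed over all unordered pairs $\{i,j\}$.

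\begin{theorem}\label{smooth}
The following are equivalent for a web $\Gamma$.
\begin{enumerate}
\item[(a)] All states have the same number $\kappa$ of cycles.
\item[(b)] The function $W$ is Morse--Bott.
\item[(c)] Up to a grading shift, there is an isomorphism of graded $\Z[e_1,\dots,e_N]$-modules $H^*_{U(N)}(\M(\Gamma);\Z)\cong\F_{GL_N}(\Gamma)$ taking Chern classes to dots.
\end{enumerate}
When they hold, $\M(\Gamma)$ is a smooth projective variety of dimension $\kappa$, we have $\F(\Gamma)\cong H^{*+\kappa}(\M(\Gamma);\Z)$, and \eqref{hyp} holds with $C=-\kappa$.
\end{theorem}

The counterexample of \cite[Proposition 1.3]{LZ} has $N=3$, and its underlying graph is the cube. Six of its states have $\kappa=6$ and the other eighteen have $\kappa=4$. With constant coefficients the Poincar\'e polynomial is $(1+3q^2)(1+q^2)(1+q^2+q^4)$. With coefficients in $\cP_\Gamma$ it is
\[
P_3(\Gamma)=2(q+q^{-1})^2(q^2+1+q^{-2}).
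\]
(This value follows from the square relation. The first arXiv version of \cite{LZ} prints a different one, which does not affect the conclusion drawn there.)

\subsection{Links}\label{links}
Let $D$ be a diagram of an oriented link $L$. Each crossing has two resolutions, the oriented smoothing and the web with a $2$-colored edge. Let $\M(D)$ be the space of ways to place a line of $\C^N$ on each edge of the underlying $4$-valent graph, so that at each crossing the four lines decorate at least one of the two resolutions. It is the union of the moduli spaces of all the resolutions of $D$.

Rotate the crossings to point upward and form an upward presentation, with the new curves avoiding the crossings. Replace every crossing by its $2$-colored resolution, and let $(X,W)$ be the pair attached to this web. For a crossing $c$, let $Y_c$ be the hypersurface on which the regions below and above the $2$-colored edge carry the same subspace.

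In the Khovanov--Rozansky complex, a crossing contributes either the \emph{zip} map, from the smoothing to the $2$-colored resolution, or the \emph{unzip} map in the other direction. Which one occurs depends on the sign of the crossing. Let $Y_+$ be the union of the $Y_c$ for crossings of the first kind, and $Y_-$ the union for the second kind. Put
\[
X_D=X\setminus Y_+,\qquad Z_D=\big(W^{-1}(1)\cup Y_-\big)\cap X_D .
\]

\begin{theorem}\label{linkthm}
The space $\M(D)$ is homeomorphic to a projective variety, and it carries a perverse sheaf $\cP_D$ with
\[
H^*(\M(D);\cP_D)\cong H^{*+\dim X}(X_D,Z_D;\Z).
\]
There is a spectral sequence converging to this group whose $E_2$ page is the integral $\mathfrak{sl}(N)$ homology $KR_N(L;\Z)$. It degenerates at $E_2$ over $\Q$. Up to an overall shift of the homological degree $p$ and the quantum degree $j$,
\[
KR_N^{p,j}(L;\Q)\cong\operatorname{gr}_jH^{p+j}(X_D,Z_D;\Q),
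\]
where $\operatorname{gr}_j$ denotes the weight $j$ part of the mixed Hodge structure.
\end{theorem}

\subsection{Relation to earlier work}
For $N=3$ the moduli space already appears in Khovanov's paper \cite[Section 6]{Kh}. He compares its cohomology with the state space for webs that reduce to a circle by removing digons, and notes that the cube behaves differently. Grant \cite{Gr} extended the Euler characteristic theorem of \cite{LZ} to all colors. Wang \cite{Wa} identified the colored homology of the trefoil and the Hopf link with the cohomology of their representation spaces. We know of no earlier result that recovers $P_N(\Gamma)$ or the state space from a cohomology theory on $\M(\Gamma)$ for all webs.

Several ingredients come from elsewhere. The variety $\Crit W$ turns out to be the configuration space of lattices studied by Fontaine, Kamnitzer, and Kuperberg \cite{FKK}, and we compare it with $\M(\Gamma)$ by the orthogonal complement construction of Cautis and Kamnitzer \cite{CK}. Upward presentations are the ladders of skew Howe duality \cite{CKM,QR}. The functor $\Phi$ below is a parabolic form of the Whittaker functional; compare \cite{BY}. The use of a highest weight to identify two functors follows \cite{MW}. The cycles of a state are those of \cite{Ro,RW}, and the proof of Theorem \ref{smooth} is modeled on Brion's work on Poincar\'e duality \cite{Br}.

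Vanishing cycles are used as a model for Floer homology in \cite{BBDJS,AM}, where the representation varieties are complex from the start. Weight filtrations describe HOMFLYPT homology in work of Webster and Williamson \cite{WW}. Constructions of $\mathfrak{sl}(N)$ homology from category $\mathcal O$ are given in \cite{Su,MS}.

We do not prove that the sheaf $\cP_\Gamma$ is independent of the upward presentation, although Theorem \ref{main} shows that its cohomology is. We also do not exclude that the numerical equality \eqref{hyp} holds for some web that fails the conditions of Theorem \ref{smooth}.

\section{Proofs}
We first recall what we need about foams, and then compute the critical locus. Next we show that foams act on the vanishing cycle cohomology. An edge of color greater than $N$ makes the critical locus empty, and this will force the action to agree with the action on state spaces. The last two subsections prove Theorems \ref{smooth} and \ref{linkthm}.

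\subsection{Foams}
We use the following known results.

\smallskip\noindent
(A) \cite{Wu}, \cite[Section 4]{QR}, \cite{RW}, \cite[Sections 1.6 and 3]{ETW}. The complex of a knotted web is invariant, up to homotopy equivalence and a shift, under the second and third Reidemeister moves and under sliding a strand across a vertex. If one strand at a crossing has color $N$, then the complex of that crossing has a single nonzero term, the crossing web. An $N$-colored circle can be deleted without changing the state space. So can a digon with sides of colors $a$ and $N$ on an edge of color $N-a$. These maps are given by foams supported where the move takes place. The dot $e_i$ on an $N$-colored edge acts by $e_i\in\Bbbk$, which is zero if $G$ is trivial.

\smallskip\noindent
(B) \cite[Section 3]{QR}, \cite[Section 4]{RW}. For fixed $k$ there is a graded $\Z$-linear category $\cC$ whose objects are the upward webs, with no bound on the colors, and whose morphisms are foams modulo local relations. The morphisms are generated by dots, isotopies, associativity isomorphisms, creation and annihilation of a digon, and zip and unzip. For edges of colors $a,b$, the digon foams have degree $-ab$, while zip and unzip have degree $ab$. Let $\cC_N$ be the quotient by the foams that pass through a web with a color greater than $N$. The state space $\F_G$ is a functor on $\cC_N$. We write $\one$ for the web consisting of $k$ vertical edges.

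\smallskip\noindent
(C) \cite[Appendix A]{HRW}, based on \cite{QR,We}. There is a functor from $\cC$ to singular Bott--Samelson bimodules, which is fully faithful over $\Q$. The bimodule of a web is the tensor product of the rings of symmetric polynomials of its edges, modulo the relations identifying the two sides of each vertex. Up to sign, digon creation is the inclusion, digon annihilation is the Sylvester operator, and unzip is the natural quotient map. Zip sends $1$ to $\pm\prod(x-y)$, where $x$ runs over the variables of the lower left edge and $y$ over those of the upper right edge.

These formulas are integral and the bimodules are torsion-free, so the functor is defined over $\Z$. Full faithfulness implies that $\End(\one)\otimes\Q$ is generated by dots.

\smallskip\noindent
(D) \cite{CKM}, \cite{KL}, \cite[Section 3]{QR}. Every upward web is isotopic to a ladder whose uprights have colors $(N,\dots,N,0,\dots,0)$ at both ends. Let $\mathsf E_i$ be the rung carrying one unit of color from upright $i+1$ to upright $i$, and let $\mathsf F_i$ be the opposite rung. A ladder with a negative color is zero. In $\cC_N$, a rung of color $a$ is a summand of $\mathsf E_i^a$ or $\mathsf F_i^a$, up to a shift. Moreover $\mathsf E_i\mathsf F_j$ is a summand of the direct sum of $\mathsf F_j\mathsf E_i$ and finitely many shifted copies of the ladder with no rungs.

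\begin{lemma}\label{summand}
In $\cC_N$, every web is a summand of a finite sum of shifted copies of $\one$.
\end{lemma}

\begin{proof}
By (D) it suffices to treat a word in the $\mathsf E_i$ and $\mathsf F_i$. The colors at its two ends agree, so a nonempty word contains some $\mathsf E_i$. Consider the lowest such rung. If it is the lowest rung of all, it produces a color $N+1$ or $-1$, and the web is zero. Otherwise some $\mathsf F_j$ lies just below it. By (D) the word is then a summand of a sum of shorter words and of one word in which this $\mathsf E_i$ is one step lower. Induct on the length of the word and then on the position of this rung.
\end{proof}

\subsection{Upward presentations}

\begin{lemma}\label{upward}
Let $\Gamma'$ be an upward presentation of $\Gamma$. Then $\M(\Gamma)\cong\M(\Gamma')$ and $\F_G(\Gamma)\cong\F_G(\Gamma')$, compatibly with tautological bundles and dots on the edges of $\Gamma$. The states and their cycles correspond. For a link diagram, the same construction changes the Khovanov--Rozansky complex only by a homotopy equivalence and an overall shift.
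\end{lemma}

\begin{proof}
Given a decoration of $\Gamma$, put $\C^N$ on the new $N$-colored edges. On each reversed arc, and on the middle edge of each crossing web, put the orthogonal complement of the original subspace. This identifies the moduli spaces, the states, and the cycles.

For the state spaces, add $k$ distant circles of color $N$ and slide them over $\Gamma$. Arrange that the $i$th circle follows the curve extending $\alpha_i$ through the strip, and returns to the right of $\Gamma$. Displace it slightly from $\alpha_i$, so that at each end of $\alpha_i$ it lies on the side away from the adjoining upward arc.

If these two sides differ, the circle crosses $\alpha_i$ once. Stretching the middle edge of the resulting crossing web along $\alpha_i$ gives the local picture of $\Gamma'$. If the sides agree, use a second Reidemeister move to make the circle cross $\alpha_i$ twice. The two crossing webs give the same picture with an extra digon of colors $a$ and $N$, which we delete. By (A), we obtain an isomorphism up to a shift. The shift is zero, because the polynomials $P_N$ are symmetric under $q\mapsto q^{-1}$. The same moves prove the statement about links.

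Each move commutes with the dots placed away from it. At a vertex with colors $a,N-a,N$, the dots on the $N$-edge are scalars, so the dots on the $(N-a)$-edge determine those on the $a$-edge. Hence a dot can be carried through a crossing web, and the isomorphism respects the dots on all edges of $\Gamma$.
\end{proof}

From now on all webs are upward.

\subsection{The critical locus}
Let $\xi\in\mathfrak{gl}_d$ map the $j$th copy of $\C^N$ identically to the $(j-1)$st, and kill the first. Then $E_j=\ker\xi^j$ and $\chi(u)=\tr(\xi u)$. For a flag $F$, let $\mathfrak p_F$ be the Lie algebra of its stabilizer. Under the trace form, the cotangent space of the flag variety at $F$ is
\[
\mathfrak n_F=\mathfrak p_F^\perp=\{\eta:\eta F_j\subset F_{j-1}\text{ for all }j\}.
\]

\begin{proposition}\label{crit}
The critical scheme of $W$ is the closed subscheme $Q(\Gamma)\subset B(\Gamma)$ on which $\xi V_{R'}\subset V_R$ for every edge with $R$ on its left and $R'$ on its right. It lies in $\pi^{-1}(E)$. It is empty if some color exceeds $N$.
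\end{proposition}

\begin{proof}
Cut the strip by horizontal lines so that each slice contains one vertex. A point $x\in B(\Gamma)$ is then a sequence of flags $F^0=E,F^1,\dots,F^r=\pi(x)$. It lies in $Q(\Gamma)$ exactly when $\xi\in\mathfrak n_{F^i}$ for all $i$. In that case $F^r_j\subset\ker\xi^j=E_j$ for all $j$, so $F^r=E$. In particular $Q(\Gamma)\subset X$.

Let $x\in X$, and let $\eta\in\mathfrak n_{F^r}$ be the differential of $\chi$ at $F^r$. The function $\chi$ is a homomorphism $U\to\C$, so $\tr(\eta A)=\tr(\xi A)$ for all $A$ in the Lie algebra of $U$. This says that the strictly upper triangular blocks of $\eta$ are those of $\xi$. Consequently $\eta\in\mathfrak n_E$ if and only if $\eta=\xi$, and this holds when $F^r=E$.

For $i<r$ and $A\in\mathfrak p_{F^i}$, move $F^{i+1},\dots,F^r$ by $\exp(tA)$ and keep the earlier flags fixed. This is a path in $B(\Gamma)$. The stabilizer of $F^i$ is transitive on the choices of $F^{i+1}$, so the velocities of these paths span the tangent space at $x$. The derivative of $W$ along such a path is $\tr(\eta A)$.

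Hence $x$ is critical if and only if $\eta\in\mathfrak n_{F^i}$ for all $i$. The case $i=0$ forces $\eta=\xi$, so a critical point lies in $Q(\Gamma)$. Conversely, a point of $Q(\Gamma)$ has $F^r=E$, hence $\eta=\xi$, and so it is critical. The argument applies equally to points with values in any local $\C$-algebra, which gives the equality of schemes.

Finally, $\xi V_{R'}\subset V_R$ implies $\dim V_{R'}-\dim V_R\leq\dim\ker\xi=N$.
\end{proof}

Put $\mathcal O=\C[[z]]$ and $\mathcal K=\C((z))$, and let
\[
\mathcal H=\mathcal K^N/\mathcal O^N=\bigoplus_{s\geq1}z^{-s}\C^N
\]
with its standard Hermitian product. We identify $\C^d$ with the sum of the first $k$ terms, so that $\xi$ is multiplication by $z$. Let $\ev:\mathcal H\to\C^N$ be the sum of the coefficients. For $V\subset V'$ we write $V'\ominus V$ for the orthogonal complement of $V$ in $V'$.

\begin{proposition}\label{homeo}
Decorating the edge between $R$ and $R'$ by $\ev(V_{R'}\ominus V_R)$ defines a $U(N)$-equivariant homeomorphism $Q(\Gamma)\to\M(\Gamma)$. It identifies $V_{R'}/V_R$ with the tautological bundle of the edge.
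\end{proposition}

\begin{proof}
Let $V\subset\mathcal H$ be finite-dimensional and stable under $z$, and let $z^{-1}V$ be its preimage under $z$. We claim that
\begin{equation}\label{isom}
\ev:z^{-1}V\ominus V\longrightarrow\C^N
\end{equation}
is an isometric isomorphism. Both sides have dimension $N$. If $v,w$ lie in the left side, then $z^mv$ and $z^mw$ lie in $V$ for $m\geq1$. Therefore
\[
\langle\ev v,\ev w\rangle=\langle v,w\rangle+\sum_{m\geq1}\big(\langle z^mv,w\rangle+\langle v,z^mw\rangle\big)=\langle v,w\rangle ,
\]
which proves the claim.

At a point of $Q(\Gamma)$, the three regions at a vertex carry $z$-stable subspaces $V\subset V'\subset V''\subset z^{-1}V$. The space $V''\ominus V$ is the orthogonal sum of $V'\ominus V$ and $V''\ominus V'$. By \eqref{isom} we obtain a decoration.

Conversely, take a decoration and a horizontal line missing the vertices. Start with $V=0$ on the left. On crossing an edge decorated by $A$, add to $V$ the preimage of $A$ under \eqref{isom}. The new subspace $V'$ satisfies $zV'\subset V$, so the process can continue.

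We check that nothing changes as the line passes a vertex. Let $A\perp A'$, and let $V'$ and $V''$ be obtained from $V$ using $A$ and $A\oplus A'$ respectively. Then $V''\ominus V'$ lies in $z^{-1}V'\ominus V'$, and its image under $\ev$ is $A'$. So $V''$ is also obtained from $V'$ using $A'$.

Thus each region receives a well-defined subspace. The bottom regions receive $E$, and every subspace lies in that of the rightmost region, which is $\C^d$. This construction inverts the map in the statement. That map is therefore a continuous bijection between compact Hausdorff spaces. The remaining assertions are clear from its definition.
\end{proof}

\begin{lemma}\label{base}
If all colors are at most $N$, there is a state $\sigma_0$ that lies on every irreducible component of $Q(\Gamma)$. If the scheme $Q(\Gamma)$ is smooth at $\sigma_0$, then it is smooth everywhere.
\end{lemma}

\begin{proof}
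Let $b_1,\dots,b_N$ be the standard basis of $\C^N$. Define a $z$-linear operator $y$ on $\C^d$ by $yb_i=b_{i-1}$ for $i>1$ and $yb_1=zb_N$. Then $y^N=\xi$, and $y$ is nilpotent with a single Jordan block. The group $\{\exp(ty)\}$ commutes with $\xi$, so it acts on $Q(\Gamma)$. Its only fixed point is $V_R=\ker y^{n(R)}$, which is a state. By Borel's fixed point theorem, this point lies in every nonempty closed invariant subset. Apply this to the irreducible components and to the singular locus.
\end{proof}

\subsection{Vanishing cycles}
Let $P\subset GL_d(\C)$ be the stabilizer of $E$. It contains $G$, acting diagonally, and it acts on $B(\Gamma)$. For a $P$-equivariant constructible complex $\cS$ on $\Fl$, put
\[
\Phi_G(\cS)=H_G^*\big(U,\chi^{-1}(1);\cS\big).
\]
We also put $\cS_\Gamma=R\pi_*\Z_{B(\Gamma)}[\dim B(\Gamma)]$. Thus $\cS_\one$ is the skyscraper sheaf at $E$, and $\Phi_G(\cS_\one)=\Bbbk$.

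\begin{lemma}\label{phi}
For a $P$-equivariant constructible complex $K$ on $B(\Gamma)$, there are natural isomorphisms
\[
H_G^*(X,W^{-1}(1);K)=\Phi_G(R\pi_*K)\cong H_G^*(\pi^{-1}(E);\varphi_WK).
\]
In particular $\Phi_G(\cS_\Gamma)\cong H_G^*(\M(\Gamma);\cP_\Gamma)$, and this vanishes if some color exceeds $N$.
\end{lemma}

\begin{proof}
Let $t\in\C^*$ act on the $j$th copy of $\C^N$ by $t^j$. This is a subgroup of $P$ commuting with $G$. It acts on the affine space $U$ with positive weights, and $\chi$ has weight one. The action identifies $\{\re\chi>0\}$ with the product of $\chi^{-1}(1)$ and a half-plane, compatibly with equivariant complexes. Hence $\Phi_G(R\pi_*K)$ is the equivariant cohomology over $U$ of
\[
R\Gamma_{\{\re\chi\leq0\}}R\pi_*K=R\pi_*R\Gamma_{\{\re W\leq0\}}K .
\]
This complex is conic for the contracting action of $\R_{>0}$. Its cohomology over $U$ is therefore that of its stalk at the origin $E$ \cite[Section 3.7]{KS}. Proper base change computes the stalk and gives the isomorphism. The last assertion follows from Propositions \ref{crit} and \ref{homeo}.
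\end{proof}

\subsection{The action of foams}

\begin{lemma}\label{paving}
The variety $\pi^{-1}(E)$ has a paving by affine spaces.
\end{lemma}

\begin{proof}
Allow arbitrary colors at the top of the web. We show that the fiber over every coordinate flag $F$ is paved, by induction on the number of vertices. Let $\pi'$ be the map for the web with its highest vertex removed.

If that vertex is a split, then $\pi^{-1}(F)$ is the fiber of $\pi'$ over a coarsening of $F$. If it is a merge, then $\pi^{-1}(F)$ is the preimage under $\pi'$ of a Grassmannian of refinements of $F$. Each Schubert cell of this Grassmannian is a free orbit of a group of upper unitriangular matrices, passing through a coordinate flag $F'$. This group lies in $P$, so the preimage of the cell is the product of the cell with $\pi'^{-1}(F')$.
\end{proof}

\begin{lemma}\label{faithful}
A morphism $\cS_\Gamma\to\cS_{\Gamma'}[i]$ in the $P$-equivariant derived category is determined by the map it induces on $P$-equivariant cohomology.
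\end{lemma}

\begin{proof}
Write $B=B(\Gamma)$, $B'=B(\Gamma')$ and $Z=B\times_{\Fl}B'$. The morphisms of all degrees form the equivariant Borel--Moore homology $H^P_*(Z)$. A class acts on cohomology as the correspondence given by its image in $H^P_*(B\times B')$ \cite[Section 8.6]{CG}. The cohomology of $B$ and $B'$ is free over $H_P^*(\mathrm{pt})$, so by the K\"unneth formula and Poincar\'e duality the action determines this image. It remains to show that $H^P_*(Z)\to H^P_*(B\times B')$ is injective.

Let $T_d$ be the diagonal torus of $GL_d(\C)$. By the splitting principle, $H^P_*$ injects into $H^{T_d}_*$, so we may replace $P$ by $T_d$. The variety $Z$ is the fiber over $E$ for the web obtained by stacking the reflection of $\Gamma'$ on top of $\Gamma$. By Lemma \ref{paving} its homology is free and even. Thus $H^{T_d}_*(Z)$ is free over $H^*_{T_d}(\mathrm{pt})$, and it suffices to prove injectivity over the field of fractions. There, by the localization theorem, the two groups have bases given by their finitely many fixed points. The map is an inclusion of bases.
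\end{proof}

\begin{proposition}\label{functor}
The assignment $\Gamma\mapsto\cS_\Gamma$ extends to a graded functor from $\cC$ to the $P$-equivariant derived category of $\Fl$. Dots act by the Chern classes of the bundles $V_{R'}/V_R$. Up to sign, the other generators act by pull-back and push-forward.
\end{proposition}

\begin{proof}
Since $B(\Gamma)$ is a tower of Grassmann bundles, $H^*_P(B(\Gamma))$ is the bimodule of (C). The variables of an edge are the Chern roots of $V_{R'}/V_R$. We realize each generator geometrically.

Isotopies and associativity moves do not change $B(\Gamma)$. Creating a digon with colors $a,b$ replaces $B(\Gamma)$ by a Grassmann bundle over it, with fibers of dimension $ab$. Pull-back along this bundle is the inclusion of (C), and push-forward is the Sylvester operator up to sign.

Unzipping a pair of edges of colors $a,b$ passes to the subvariety on which the regions below and above the thick edge carry the same subspace. This subvariety is smooth of codimension $ab$. It is the transverse zero locus of the natural map from the bundle of the lower left edge to the bundle of the upper right edge. Restriction to it is the quotient map of (C). Push-forward from it sends $1$ to the Euler class $\pm\prod(x-y)$, and so it is the zip map up to sign.

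All these maps of varieties are proper, are $P$-equivariant, and commute with the maps to $\Fl$. Pull-back and push-forward along them, and multiplication by Chern classes, are therefore induced by morphisms between the complexes $\cS_\Gamma$. The shifts by $\dim B(\Gamma)$ give these morphisms the degrees listed in (B). Adjust their signs so that they induce exactly the maps of (C). The defining relations of $\cC$ then hold on equivariant cohomology, and by Lemma \ref{faithful} they hold for the morphisms themselves.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{upward} we may take $\Gamma$ to be upward. Part (1) follows from Propositions \ref{crit} and \ref{homeo} and Lemma \ref{base}.

Consider the two graded functors from $\cC$ to $\Bbbk$-modules given by
\[
\Psi_1(\Gamma)=\F_G(\Gamma),\qquad\Psi_2(\Gamma)=\Phi_G(\cS_\Gamma).
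\]
Both factor through $\cC_N$, the first by (B) and the second by Lemma \ref{phi}. Both send $\one$ to $\Bbbk$. In both, the dot $e_i$ on any edge of $\one$ acts as $e_i\in\Bbbk$. For $\Psi_2$ this is because $E_j/E_{j-1}$ is the standard representation of $G$. Since dots generate $\End(\one)\otimes\Q$ and $\Bbbk$ is torsion-free, the whole ring $\End(\one)$ acts on $\Psi_1(\one)$ and $\Psi_2(\one)$ in the same way.

For $s=1,2$ there is a natural map
\begin{equation}\label{universal}
\Hom_{\cC_N}(\one,\Gamma)\otimes_{\End(\one)}\Bbbk\longrightarrow\Psi_s(\Gamma),\qquad f\otimes v\mapsto\Psi_s(f)v ,
\end{equation}
where $\Hom$ includes morphisms of all degrees. It is an isomorphism for $\Gamma=\one$. It is therefore an isomorphism for sums of shifts of $\one$ and for their summands, and so for every $\Gamma$ by Lemma \ref{summand}. The left side does not depend on $s$. Hence $\Psi_1$ and $\Psi_2$ are naturally isomorphic.

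By Lemma \ref{phi}, $\Psi_2(\Gamma)=H_G^*(\M(\Gamma);\cP_\Gamma)$. Propositions \ref{homeo} and \ref{functor} identify the action of the dots and of the other foams. This proves (2) and (3).
\end{proof}

\subsection{The Morse--Bott case}
Let $T\subset GL_N(\C)$ be the diagonal torus, with weights $t_1,\dots,t_N$. Its fixed points on $Q(\Gamma)\cong\M(\Gamma)$ are the states.

The fixed locus of the subtorus $t_i=t_j$ is a disjoint union of products of projective lines, with one factor for each $(i,j)$-cycle. Indeed, along such a cycle a fixed decoration meets the plane $\langle b_i,b_j\rangle$ in a line. At a vertex this line either persists or is replaced by its orthogonal complement in the plane. The replacement occurs exactly where the directions of the edges along the cycle reverse, which happens an even number of times. So the line can be chosen freely on each cycle.

For a state $\sigma$, let $f_i(R)$ be the number of edges containing $i$ that are met by a horizontal path from the far left to $R$. The function $f_j-f_i$ vanishes on the regions along the boundary of the strip. It jumps by $\pm1$ across the $(i,j)$-cycles, and it does not change across other edges.

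\begin{lemma}\label{tangent}
The Zariski tangent space of $Q(\Gamma)$ at $\sigma$ has only weights $t_i-t_j$ with $i\neq j$. The multiplicity of $t_i-t_j$ is the number of $(i,j)$-cycles across which $f_j-f_i$ increases inward. In particular, the tangent space has dimension $\kappa(\sigma)$.
\end{lemma}

\begin{proof}
The preimage of $V_R$ in $\mathcal K^N$ is the lattice $L_R=\bigoplus_i z^{-f_i(R)}\mathcal O\,b_i$. Let $\mathfrak p_R\subset\mathfrak{gl}_N(\mathcal K)$ be its stabilizer. A first order deformation of this lattice has the form $(1+\varepsilon A_R)L_R$, with $A_R\in\mathfrak{gl}_N(\mathcal K)/\mathfrak p_R$.

Across an edge, the deformed lattices must satisfy $zL_{R'}\subset L_R\subset L_{R'}$. By choosing a basis adapted to the deformed pair, we see that this holds exactly when a single matrix induces both deformations. That is,
\[
A_R-A_{R'}\in\mathfrak p_R+\mathfrak p_{R'} .
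\]
We also require $A_R=0$ on the bottom regions.

Let $E_{ij}$ be the matrix taking $b_j$ to $b_i$. Then $z^sE_{ij}$ has weight $t_i-t_j$, and it lies in $\mathfrak p_R$ exactly when $s\geq f_j(R)-f_i(R)$. So its coefficient in $A_R$ is defined on the regions with $f_j-f_i>s$. It must agree on adjacent such regions, and it vanishes on the boundary regions. We get one parameter for each component of $\{f_j-f_i>s\}$ that does not reach the boundary of the strip.

If $i=j$ there are no such components. If $i\neq j$, take the outer boundary of each one. As $s$ varies, this gives a bijection with the cycles in the statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
By Proposition \ref{crit}, condition (b) says that the scheme $Q(\Gamma)$ is smooth.

\emph{(a) implies (b).} Choose a state $\sigma$ minimizing $\sum_R\sum_i i\,f_i(R)$. Let $i<j$, and suppose that $f_j-f_i$ increases inward across some $(i,j)$-cycle. Exchanging $i$ and $j$ along this cycle gives another state. Inside the cycle it lowers $f_j$ by one and raises $f_i$ by one, which contradicts minimality. By Lemma \ref{tangent}, the weights of $T_\sigma Q(\Gamma)$ therefore lie in an open half-space.

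The space $T_\sigma Q(\Gamma)$ is the kernel of the Hessian of $W$. Linearize the action of the compact torus near $\sigma$, and choose an invariant complement to this kernel. The vanishing of the derivatives of $W$ along the complement defines a smooth invariant germ $\Sigma$, tangent to the kernel, with $\Crit W=\Crit(W|_\Sigma)$. The invariant holomorphic function $W|_\Sigma$ is constant, because every nonconstant monomial has nonzero weight. Hence $Q(\Gamma)$ has a component of dimension $\kappa(\sigma)$.

This component contains $\sigma_0$ by Lemma \ref{base}. The tangent space there has dimension $\kappa(\sigma_0)=\kappa(\sigma)$. So $Q(\Gamma)$ is smooth at $\sigma_0$, and therefore everywhere.

\emph{(b) implies (c).} The variety $Q(\Gamma)$ is connected, and it has dimension $\kappa$ by Lemma \ref{tangent}. By the Morse--Bott lemma, $\cP_\Gamma$ is a rank one local system placed in degree $-\kappa$. A smooth projective variety with finitely many torus fixed points is paved by affine spaces, by Bia\l ynicki-Birula's theorem. So $H^1(Q(\Gamma);\Z/2)=0$ and the local system is trivial. It is also equivariantly trivial, since $G$ is connected. Theorem \ref{main} now gives (c) and the final assertions of the theorem.

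\emph{(c) implies (a).} Put $S=\Q[t_1,\dots,t_N]$ and $H=H_T^*(\M(\Gamma);\Q)$. The sheaf $\cP_\Gamma\otimes\Q$ is Verdier self-dual \cite{Ma}, and its $T$-equivariant cohomology is free over $S$ by Theorem \ref{main}. As $\M(\Gamma)$ is compact, this cohomology has a perfect homogeneous $S$-bilinear pairing for which the Chern classes are self-adjoint. By (c), $H$ is free and has such a pairing too.

By the localization theorem, $H$ embeds with full rank in the ring of $S$-valued functions on the set of states. The Chern classes separate the states, so the pairing has the form
\[
\langle f,g\rangle=\sum_\sigma\frac{f(\sigma)g(\sigma)}{\varepsilon_\sigma},
\]
where the $\varepsilon_\sigma$ are nonzero homogeneous rational functions, all of the same degree.

Localize at the prime generated by an irreducible polynomial $p$. The stabilizer in $T$ of any decoration is defined by equations of the form $t_i=t_j$. If $p$ is not proportional to any $t_i-t_j$, then $H_{(p)}=\bigoplus_\sigma S_{(p)}$. Since the pairing is perfect, every $\varepsilon_\sigma$ has order zero along $p$.

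If $p=t_i-t_j$, then $H_{(p)}$ is a product of algebras $\Lambda=H_T^*((\CP^1)^r;\Q)_{(p)}$, one for each component of the fixed locus of the subtorus $t_i=t_j$. Integration $\int f=\sum\pm f(\sigma)/p^r$ defines a perfect pairing on $\Lambda$. So our pairing on $\Lambda$ is $\int ufg$ for some $u\in\Lambda$, and $u$ is a unit because our pairing is perfect. Thus $\varepsilon_\sigma$ has order $r$ along $p$, and $r$ is the number of $(i,j)$-cycles of $\sigma$.

It follows that $\varepsilon_\sigma$ has degree $\kappa(\sigma)$ in the variables $t_i$. Hence $\kappa(\sigma)$ is independent of $\sigma$.
\end{proof}

\subsection{Proof of the theorem on links}

\begin{proof}[Proof of Theorem \ref{linkthm}]
For a set $I$ of crossings, let $\Gamma_I$ be the upward web in which the crossings of $I$ are smoothed and the others have a $2$-colored edge. Write $I=I_+\sqcup I_-$ according to the two kinds of crossing. Put $B=B(\Gamma_\emptyset)$ and $n=\dim B$, and regard the $Y_c$ as hypersurfaces in $B$. The intersection $Y_I=\bigcap_{c\in I}Y_c$ is $B(\Gamma_I)$. Each $Y_c$ comes from a section of one of the $\CP^1$-bundles in the tower $B$, so the $Y_c$ form a normal crossing divisor.

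\emph{The sheaf.} Let $j_c$ be the inclusion of $B\setminus Y_c$. Put $K_c=Rj_{c*}\Z$ for a crossing of the first kind, and $K_c=j_{c!}\Z$ for one of the second kind. Define
\[
K=\Big(\bigotimes_cK_c\Big)[n],\qquad\cP_D=\varphi_WK .
\]
In local coordinates, $K$ is an external product of perverse sheaves on discs. So it is perverse, and it is obtained from $\Z[n]$ by extending by zero across $Y_-$ and then taking the direct image across $Y_+$. By Proposition \ref{crit}, the hypersurface $W^{-1}(1)$ is transverse to every $Y_I$. Hence
\begin{equation}\label{pair}
H^*(X,W^{-1}(1);K)=H^{*+n}(X_D,Z_D;\Z).
\end{equation}

For the first kind of crossing, $K_c$ is the cone of the Gysin map $\Z_{Y_c}[-2]\to\Z_B$. For the second kind, $K_c[1]$ is the cone of the restriction $\Z_B\to\Z_{Y_c}$. The tensor product of these two-step filtrations is a filtration of $K$ whose graded pieces are
\begin{equation}\label{pieces}
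\bigoplus_{|I_-|-|I_+|=p}\Z_{Y_I}[n-|I|] .
\end{equation}
Its connecting maps are the Gysin and restriction maps between the $Y_I$, with the signs of a tensor product.

It follows that $\cP_D$ is supported on the projective variety $\bigcup_IQ(\Gamma_I)\subset\pi^{-1}(E)$. Apply the formula of Proposition \ref{homeo} to the edges of $D$. This defines a continuous map from that union onto $\bigcup_I\M(\Gamma_I)=\M(D)$. It is injective, because the subspaces $V_R$ can be reconstructed along horizontal lines that avoid the crossings. So it is a homeomorphism. Lemma \ref{phi} and \eqref{pair} now give the first assertion.

\emph{The spectral sequence.} The filtration gives a spectral sequence converging to \eqref{pair}. By \eqref{pieces} and Theorem \ref{main}, the $p$th column of its $E_1$ page is the sum of the state spaces $\F(\Gamma_I)$ with $|I_-|-|I_+|=p$. The total degree $i$ is the degree in the state space. By Proposition \ref{functor}, the differential $d_1$ is the signed sum of the zip and unzip maps.

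This is the Khovanov--Rozansky complex, so by Lemma \ref{upward} we have $E_2=KR_N(L;\Z)$. Zip and unzip have degree one, and the differential preserves the quantum degree. Up to an overall shift, the homological degree is therefore $p$ and the quantum degree is $j=i-p$.

\emph{Degeneration.} We first claim that, for any upward web, $H^s(X,W^{-1}(1);\Q)$ is pure of weight $s$. By \eqref{universal}, this group is spanned by images of morphisms from the skyscraper sheaf $\cS_\one$. It is therefore a quotient of the cohomology of $X$ in degree $s$ with supports in $\pi^{-1}(E)$. By Lemma \ref{paving}, the latter group is spanned by classes of algebraic cycles, which have weight $s$. This proves the claim.

Over $\Q$, the complex $K$ underlies a mixed Hodge module \cite{Sa}. Our filtration is its weight filtration, and the summand for $I$ in \eqref{pieces} carries the Tate twist $(-|I_+|)$. Thus the spectral sequence is one of mixed Hodge structures. By the claim, the contribution of $I$ in total degree $i$ is pure of weight
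\[
(i+n-|I|)+2|I_+|=n+i-p .
\]
The differential $d_r$ takes $(p,i)$ to $(p+r,i+1)$. It can preserve this weight only if $r=1$, so the spectral sequence degenerates at $E_2$. The part of $E_2$ with $i=p+j$ is then the weight $n+j$ part of $H^{n+p+j}(X_D,Z_D;\Q)$. Absorbing $n$ into the shift of $j$ completes the proof.
\end{proof}

\end{document}
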